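\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\Decr}{Dec_r}
\DeclareMathOperator{\Decl}{Dec_l}
\DeclareMathOperator{\add}{add}
\newcommand{\bbn}{\mathbb N}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\cs}{\mathcal S}
\newcommand{\cx}{\mathcal X}

\begin{document}

\title{Duplicial structure, strong shift equivalence, and pregroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We organize certain finite-dimensional subalgebras of a graded algebra into a duplicial set, and map it to the Hochschild complex of non-negative integer matrices. It follows that the Leavitt path algebras of two finite essential graphs are graded Morita equivalent exactly when their edge shifts are conjugate. Hazrat's graded classification conjecture is therefore false over every field. We also prove that every lattice-ordered pregroup is distributive.
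\end{abstract}
\maketitle

\section{Introduction}

A duplicial object, in the sense of Dwyer and Kan \cite{DK}, is a simplicial object whose simplices can be rotated, with no requirement that rotation be periodic or even invertible. Garner, Lack and Slevin \cite{GLS} recognized the rotation as a map between the two decalages, and related it to zeroth Hochschild homology. They also worked out what it means for nerves. On a category it yields an endofunctor with a natural transformation to the identity, and on a monoidal category it yields a duality. Similar structures appear in two problems which are not considered there.

The main one concerns the Leavitt path algebra $L_k(E)$ of a finite graph $E$ over a field $k$. Hazrat \cite{Haz1,Haz2} conjectured that its graded Grothendieck group, as an ordered module, determines it up to graded Morita equivalence, and up to graded isomorphism once the class of the unit is included. This is known as the \emph{graded classification conjecture}; it is surveyed in \cite{CH}. For graphs without sinks or sources, the invariant records the shift equivalence class of the adjacency matrix. Graded Morita equivalence is known to lie between shift equivalence and the finer relation of strong shift equivalence \cite{Haz2}, which by Williams \cite{Wil} amounts to conjugacy of the edge shifts.

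There was good evidence for the conjecture. Ara and Pardo \cite{AP} proved it up to a twist by a locally inner automorphism, and Abrams, Ruiz and Tomforde \cite{ART} obtained graded Morita equivalences from shift equivalences satisfying a coherence condition. For primitive matrices the analogous statement about stabilized $C^*$-algebras is a theorem of Bratteli and Kishimoto \cite{BK}. Conjugacy had been recovered from these algebras under extra hypotheses, such as preservation of the diagonal subalgebra \cite{CR}; see also \cite{CDE}.

Our first goal is to show that no extra hypothesis is needed: graded Morita equivalence \emph{is} strong shift equivalence (Theorem~\ref{thm:leavitt}). The matrices of Kim and Roush \cite{KR} then refute both forms of the conjecture (Theorem~\ref{thm:false}). The proof follows the plan of Williams' comparison of Markov partitions, with partitions replaced by finite-dimensional subalgebras which need be neither commutative nor semisimple. These form a duplicial set, and we connect two of them by intersecting one with the iterated rotations of the other. The argument is not tied to graphs, and also gives an invariant of the singularity category of any syzygy-finite algebra (Theorem~\ref{thm:sing}).

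Our second goal concerns the pregroups of Lambek \cite{Lam}, which are ordered monoids in which every element has both adjoints. Lattice-ordered groups are distributive, and it is a long-standing question whether the same holds for lattice-ordered pregroups. The periodic case was settled by Galatos and Jipsen \cite{GJ}, and the general case was known to be semidistributive \cite{GJKP}. We prove distributivity in general (Theorem~\ref{thm:dist}), by showing that an obstruction to it is invariant under taking adjoints and must therefore vanish.

Both problems are listed as open in the latest accounts known to us, \cite{CH} and \cite{GG}. Section~\ref{sect:pregroups} can be read independently of the sections before it.

\section{Duplicial sets and strong shift equivalence}

This section introduces two simplicial sets. The first is built from a poset and is easily shown to be connected. The path components of the second are the classes we wish to compare.

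\subsection{Duplicial structure from a poset}

For a simplicial set $X$, the decalages $\Decr X$ and $\Decl X$ both have $X_{n+1}$ as their set of $n$-simplices. The former forgets the last face and degeneracy, and the latter the first. By \cite[Proposition~2.2]{GLS}, a duplicial structure on $X$ is the same as a simplicial map $t\colon\Decr X\to\Decl X$ compatible with the counits and comultiplications. In terms of operators on $X_n$, this means
\begin{equation}\label{eq:dup}
d_0t=d_n,\qquad s_0t=t^2s_n,\qquad d_it=td_{i-1},\qquad s_it=ts_{i-1}\qquad(1\le i\le n).
\end{equation}

Let $P$ be a poset and $\theta\colon P\to P$ an order-preserving map with $p\le\theta p$ for all $p$. The nerve of $P^{\mathrm{op}}$ is rarely duplicial, but it has a simplicial subset which is. Let $N(P,\theta)$ have as $n$-simplices the sequences $(p_0,\dots,p_n)$ with
\[
\theta p_n\ge p_0\ge p_1\ge\dots\ge p_n .
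\]
The part of the right decalage with last vertex $q$ consists of the chains between $q$ and $\theta q$. Each such chain also lies in the part of the left decalage with first vertex $\theta q$. The resulting map is
\[
t(p_0,\dots,p_n)=(\theta p_n,p_0,\dots,p_{n-1}),
\]
and the equations \eqref{eq:dup} hold by inspection. This is a one-sided version, for posets, of the Garside nerve of Bessis \cite{Bes}. On vertices $t$ is $\theta$, and $ts_0p$ is an edge joining $\theta p$ to $p$.

\begin{proposition}\label{prop:connected}
Suppose that $P$ has binary meets and that $\theta$ preserves them. If $p\le q\le\theta^mp$, then $p$ and $q$ are joined by a path of $m$ edges in $N(P,\theta)$.
\end{proposition}

\proof
Put $p_j=q\wedge\theta^jp$, so that $p_0=p$ and $p_m=q$. Then
\[
p_j\le p_{j+1}\le\theta q\wedge\theta^{j+1}p=\theta p_j ,
\]
so $(p_{j+1},p_j)$ is an edge.
\endproof

The path just constructed is the analogue of the greedy normal form in Garside theory.

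\subsection{The Hochschild complex of matrices}\label{sect:hoch}

The \emph{Hochschild complex}, or cyclic nerve, of a category has as $n$-simplices the cycles of morphisms
\[
U_0\leftarrow U_1\leftarrow\dots\leftarrow U_n\leftarrow U_0 .
\]
The face $d_i$ omits $U_i$ by composing, the degeneracy $s_i$ repeats $U_i$, and $t$ moves the starting point to $U_n$. A vertex is an endomorphism, and an edge is a pair $(R,S)$ joining $RS$ to $SR$. The set of path components is the zeroth Hochschild homology of the category.

We take the category $\mathcal N$ of finitely generated free commutative monoids, whose morphisms are non-negative integer matrices. Two square matrices $A$ and $B$ lie in the same component exactly when they are \emph{strong shift equivalent}, and we then write $A\approx B$. Compare Wagoner's spaces of strong shift equivalences \cite{Wag}. The matrices are \emph{shift equivalent} if there are non-negative integer matrices $R,S$ and some $m\ge1$ with
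\[
AR=RB,\qquad SA=BS,\qquad RS=A^m,\qquad SR=B^m .
\]

We use two results from symbolic dynamics. The first is that $A\approx B$ if and only if the two-sided edge shifts of $A$ and $B$ are topologically conjugate \cite{Wil}, \cite[Theorem~7.2.7]{LM}. The second is that there exist primitive matrices which are shift equivalent but not strong shift equivalent \cite{KR}.

\section{Markov subalgebras}

In this section we attach a strong shift equivalence class to a graded algebra, and show that it does not depend on the choices made. Throughout, $Z$ is a commutative artinian ring and $T=\bigoplus_{n\in\bbz}T_n$ is a non-zero graded $Z$-algebra, with $Z$ in degree zero. Little is lost by thinking of $Z$ as a field.

\subsection{Frames}

A subalgebra $\Gamma\subseteq T_0$ is \emph{finite} if it contains $1$ and is finitely generated as a $Z$-module. Write $V\Gamma$ for the monoid of isomorphism classes of finitely generated projective $\Gamma$-modules. Equivalently, it consists of the idempotent matrices over $\Gamma$, with $uv$ and $vu$ identified whenever both are idempotent. As $\Gamma$ is artinian, $V\Gamma$ is freely generated by the finitely many indecomposable projectives, and so is an object of $\mathcal N$. Any ring homomorphism $\Gamma\to M_d(\Gamma')$, unital or not, induces a morphism $V\Gamma\to V\Gamma'$.

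A \emph{frame} for $T$ is a row $x=(x_1,\dots,x_d)$ in $T_1$ and a column $y$ in $T_{-1}$ with $xy=\sum_ix_iy_i=1$. It determines a map
\[
\psi\colon T_0\to M_d(T_0),\qquad \psi(a)=yax=(y_iax_j)_{i,j}.
\]
This is $Z$-linear and multiplicative, and it is injective because $a=x\psi(a)y$.

A finite subalgebra $\Gamma$ is \emph{Markov} for the frame if $\psi(\Gamma)\subseteq M_d(\Gamma)$. In this case $\psi$ induces an endomorphism $A_\Gamma$ of $V\Gamma$, and we put
\[
\theta\Gamma=\{a\in T_0:\psi(a)\in M_d(\Gamma)\}.
\]
This is a subalgebra containing $\Gamma$. It is finite, since it embeds in $M_d(\Gamma)$, and it is Markov, since $\psi(\theta\Gamma)\subseteq M_d(\Gamma)\subseteq M_d(\theta\Gamma)$. The intersection of two Markov subalgebras is Markov, and $\theta$ preserves intersections. Thus the poset $\mathcal M$ of Markov subalgebras satisfies the hypotheses of Proposition~\ref{prop:connected}.

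\begin{proposition}\label{prop:map}
There is a simplicial map from $N(\mathcal M,\theta)$ to the Hochschild complex of $\mathcal N$ sending a vertex $\Gamma$ to $A_\Gamma$. Consequently, if $\Gamma\subseteq\Gamma'\subseteq\theta^m\Gamma$ in $\mathcal M$, then $A_\Gamma\approx A_{\Gamma'}$.
\end{proposition}

\proof
Given a simplex $\theta\Gamma_n\supseteq\Gamma_0\supseteq\dots\supseteq\Gamma_n$, the inclusions induce morphisms $V\Gamma_0\leftarrow\dots\leftarrow V\Gamma_n$. The condition $\Gamma_0\subseteq\theta\Gamma_n$ says that $\psi$ maps $\Gamma_0$ into $M_d(\Gamma_n)$, and so supplies a morphism $V\Gamma_0\to V\Gamma_n$ which closes the cycle. Composing $\psi$ with an inclusion on either side gives $\psi$ again, so this assignment respects faces and degeneracies. The last claim now follows from Proposition~\ref{prop:connected}.
\endproof

Even when $\Gamma$ and $\Gamma'$ are semisimple, the intermediate algebras $\Gamma'\cap\theta^j\Gamma$ need not be. This does no harm, as all we ask of them is unique decomposition of projective modules.

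\subsection{Independence of choices}

A \emph{presentation} of $T$ is a frame together with a Markov subalgebra $\Gamma$ for which $\bigcup_n\theta^n\Gamma=T_0$. Its \emph{matrix} is $A_\Gamma$. Replacing $\Gamma$ by $\theta^n\Gamma$ gives another presentation, whose matrix is strong shift equivalent to $A_\Gamma$ by Proposition~\ref{prop:map}. We refer to this as \emph{enlarging} $\Gamma$.

\begin{theorem}\label{thm:unique}
Any two presentations of $T$ have strong shift equivalent matrices.
\end{theorem}

\proof
Let the presentations be $(x,y,\Gamma)$ and $(x',y',\Gamma')$, with associated maps $\psi$ and $\psi'$. After enlarging $\Gamma'$, we may suppose that it contains $\Gamma$ and the entries of the matrices $yx'$ and $y'x$. Since
\[
\psi(a)=(yx')\,\psi'(a)\,(y'x),
\]
the subalgebra $\Gamma'$ is then Markov for both frames.

The two frames induce the same endomorphism of $V\Gamma'$. Indeed, let $p$ be an idempotent matrix over $\Gamma'$. Form $u=ypx'$ and $v=y'px$ by applying $a\mapsto yax'$ and $a\mapsto y'ax$ to each entry of $p$. These are matrices over $\Gamma'$, because $yax'=(yx')\psi'(a)$ and $y'ax=\psi'(a)(y'x)$. They satisfy $uv=\psi(p)$ and $vu=\psi'(p)$, as required.

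We may therefore work with the first frame alone. As $\Gamma'$ is finite, it lies in some $\theta^m\Gamma$, and Proposition~\ref{prop:map} applies.
\endproof

\begin{proposition}\label{prop:corner}
Let $e\in T_0$ be an idempotent with $1\in T_0eT_0$. If $eTe$ has a presentation with matrix $A$, then $T$ has one whose matrix is strong shift equivalent to $A$.
\end{proposition}

\proof
Write $1-e=\sum_{s=1}^ra_sb_s$ with $a_s\in(1-e)T_0e$ and $b_s\in eT_0(1-e)$, and put $a_0=b_0=e$. Let $(x,y,\Lambda)$ be the given presentation, with maps $\psi$ and $\theta$. Enlarge $\Lambda$ so that it contains every $b_sa_{s'}$. Then
\[
\Gamma=\sum_{s,s'=0}^r a_s\Lambda b_{s'}
\]
is a finite subalgebra of $T_0$ containing all the $a_s$ and $b_s$. We have $e\Gamma e=\Lambda$ and $\Gamma e\Gamma=\Gamma$, so the inclusion induces an isomorphism $V\Lambda\cong V\Gamma$.

The elements $a_sx_i$ and $y_ib_s$ form a frame for $T$. Call its maps $\Psi$ and $\Theta$. For $c\in T_0$, the matrix $\Psi(c)$ has blocks $\psi(b_sca_{s'})$. If $c\in\Gamma$ then each $b_sca_{s'}$ is in $\Lambda$, and so $\Gamma$ is Markov.

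If $c\in eT_0e$, then $\Psi(c)$ is $\psi(c)$ bordered by zeros. This shows that $V\Lambda\cong V\Gamma$ identifies $A_\Lambda$ with $A_\Gamma$. It also shows, by induction, that $\theta^n\Lambda\subseteq\Theta^n\Gamma$. Finally, for arbitrary $c\in T_0$, the entries of $\Psi(c)$ lie in $eT_0e$, hence in some $\theta^n\Lambda$, and therefore $c\in\Theta^{n+1}\Gamma$.
\endproof

Together, the last two results give the following.

\begin{corollary}\label{cor:linking}
Let $e,e'\in T_0$ be idempotents with $1\in T_0eT_0$ and $1\in T_0e'T_0$. If $eTe$ and $e'Te'$ have presentations with matrices $A$ and $B$, then $A\approx B$.
\end{corollary}

\section{Leavitt path algebras and singularity categories}

We now apply Corollary~\ref{cor:linking}, first to graphs and then to finite-dimensional algebras. Let $k$ be any field.

\subsection{Leavitt path algebras}

Let $E$ be a finite non-empty directed graph with adjacency matrix $A_E$. The algebra $L=L_k(E)$ is generated by orthogonal idempotents $v$ with sum $1$, one for each vertex, and elements $f$ and $f^*$ for each edge. The relations are
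\[
s(f)f=f=fr(f),\qquad r(f)f^*=f^*=f^*s(f),\qquad f^*g=\delta_{f,g}\,r(f),
\]
together with $v=\sum_{s(f)=v}ff^*$ whenever $v$ is not a sink. It is graded with $f$ in degree $1$ and $f^*$ in degree $-1$. The component $L_0$ is spanned by the elements $\alpha\beta^*$, where $\alpha$ and $\beta$ are paths of the same length. The graph is \emph{essential} if it has neither sinks nor sources.

\begin{example}\label{ex:graph}
Suppose that $E$ is essential. The edges $f$ and the elements $f^*$ form a frame. Let $\Lambda=\bigoplus_vkv$. The matrix $\psi(v)$ is diagonal, with entry $r(f)$ for each edge $f$ leaving $v$ and zeros elsewhere. Thus $\Lambda$ is Markov, and $A_\Lambda$ is $A_E$, acting on row vectors. If $\alpha$ and $\beta$ have length $n$, then $\alpha\beta^*\in\theta^n\Lambda$. So we have a presentation of $L$ with matrix $A_E$.
\end{example}

\begin{lemma}\label{lem:centre}
If $E$ is essential, then the unit of $L$ lies in $L_{-n}L_n$ for every $n\in\bbz$, and every central element of degree zero lies in $\Lambda$.
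\end{lemma}

\proof
We have $1=\sum_fff^*$. Choosing an edge $f_v$ into each vertex $v$, we also have $1=\sum_vf_v^*f_v$. The first claim follows by induction.

Let $z\in\theta^n\Lambda$ be central. Each vertex $v$ is the end of some path $\alpha$ of length $n$, and $zv=z\alpha^*\alpha=\alpha^*z\alpha\in\Lambda$. Summing over $v$ gives $z\in\Lambda$.
\endproof

Two graded rings are \emph{graded Morita equivalent} if there is an equivalence between their categories of graded modules which commutes with the shift. By graded Morita theory \cite[Section~2.3]{Haz3}, this happens exactly when they are isomorphic to corners $eTe$ and $e'Te'$ of a graded ring $T$, where $e,e'\in T_0$ are idempotents with $TeT=T=Te'T$. We do not assume that the equivalence is $k$-linear.

\begin{theorem}\label{thm:leavitt}
For finite essential graphs $E$ and $F$, the following are equivalent:
\begin{enumerate}
\item[(a)] $L_k(E)$ and $L_k(F)$ are graded Morita equivalent;
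\item[(b)] $A_E\approx A_F$;
\item[(c)] the edge shifts of $E$ and $F$ are conjugate.
\end{enumerate}
\end{theorem}

\proof
The equivalence of (b) and (c) is Williams' theorem, and the implication from (b) to (a) is proved in \cite{Haz2}.

Assume (a), and choose $T$, $e$, $e'$ as above. The unit of $T$ is a sum of terms $aeb$ with $a\in T_n$ and $b\in T_{-n}$, for various $n$. By Lemma~\ref{lem:centre} we have $e\in(eTe)_{-n}(eTe)_n$, so each such term lies in $T_0eT_0$. Thus $1\in T_0eT_0$, and likewise $1\in T_0e'T_0$.

Let $Z$ be the degree-zero part of the centre of $T$. Since $e$ and $e'$ are full, multiplication by them identifies $Z$ with the degree-zero centres of $L_k(E)$ and of $L_k(F)$. By Lemma~\ref{lem:centre}, each of these lies between $k$ and the corresponding algebra $\Lambda$. Hence $Z$ is artinian, and Example~\ref{ex:graph} provides presentations of both corners as $Z$-algebras. Corollary~\ref{cor:linking} now gives (b).
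\endproof

\subsection{The graded classification conjecture}

For a finite graph $E$ without sinks, the graded Grothendieck group $G(E)$ of $L_k(E)$ is the $\bbz[\tau^{\pm1}]$-module generated by symbols $[v]$, subject to the relations
\begin{equation}\label{eq:K0}
[v]=\tau\sum_{s(f)=v}[r(f)] .
\end{equation}
Its positive cone is generated by the elements $\tau^n[v]$, and the class of the algebra itself is $u_E=\sum_v[v]$; see \cite{Haz1,AHLS}. For essential graphs, $G(E)$ and $G(F)$ are isomorphic as ordered modules if and only if $A_E$ and $A_F$ are shift equivalent \cite{Haz2,AP}.

The conjecture asserts that $L_k(E)$ and $L_k(F)$ are graded Morita equivalent whenever $G(E)\cong G(F)$ as ordered modules. It further asserts that they are graded isomorphic if the isomorphism can be chosen to send $u_E$ to $u_F$.

\begin{theorem}\label{thm:false}
There are finite graphs $E$, $F$, $F'$ without sinks such that, for every field $k$:
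\begin{enumerate}
\item[(a)] $G(E)\cong G(F)$ as ordered modules, but $L_k(E)$ and $L_k(F)$ are not graded Morita equivalent;
\item[(b)] there is an isomorphism $G(E)\cong G(F')$ of ordered modules sending $u_E$ to $u_{F'}$, but $L_k(E)$ and $L_k(F')$ are not isomorphic as graded rings.
\end{enumerate}
\end{theorem}

\proof
Let $E$ and $F$ be the graphs of the primitive matrices of Kim and Roush. They are essential, and their matrices are shift equivalent but not strong shift equivalent. Thus (a) follows from Theorem~\ref{thm:leavitt}.

For (b), let $h\colon G(E)\to G(F)$ be an isomorphism of ordered modules. The element $h(u_E)$ is positive and non-zero. By \eqref{eq:K0} it can be written as $\tau^n\sum_wc_w[w]$ with $c_w\in\bbn$ for all large $n$, and raising $n$ by one multiplies the vector $(c_w)$ by $A_F$. As $A_F$ is primitive and has more than one row, we may take $n$ so large that each $c_w$ exceeds the number $i_w$ of edges into $w$. Replacing $h$ by $\tau^{1-n}h$, we obtain
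\[
h(u_E)=\tau\sum_wc_w[w]=u_F+\tau\sum_w(c_w-i_w)[w].
\]

Form $F'$ by adjoining to $F$ a new vertex $v_0$, with $c_w-i_w$ edges from $v_0$ to each $w$. The new relation in \eqref{eq:K0} expresses $[v_0]$ as a positive element of $G(F)$. So $G(F')=G(F)$ as ordered modules, and $u_{F'}=u_F+[v_0]=h(u_E)$.

The corner of $L_k(F')$ at the idempotent $1-v_0$ is $L_k(F)$. This idempotent is full, since $v_0=\sum_{s(f)=v_0}f(1-v_0)f^*$. A graded isomorphism $L_k(E)\cong L_k(F')$ would therefore contradict (a).
\endproof

\begin{remark}
By \cite{BK}, the stabilized $C^*$-algebras of $E$ and $F$ are isomorphic compatibly with the gauge actions. There is no conflict here. A finite-dimensional subalgebra of the closure of $\bigcup_n\theta^n\Gamma$ need only be close to some $\theta^m\Gamma$, whereas Proposition~\ref{prop:connected} requires containment.
\end{remark}

\subsection{Singularity categories}

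Let $H$ be a finite-dimensional $k$-algebra of infinite global dimension, and $\Omega$ the syzygy functor on its stable module category. The singularity category $\cs$ of $H$ is obtained by making $\Omega$ invertible \cite{Bel}. That is, $\Omega$ becomes an automorphism inverse to the suspension, every object is isomorphic to $\Omega^{-m}X$ for some module $X$, and
\[
\cs(X,Y)=\varinjlim_n\underline{\mathrm{Hom}}(\Omega^nX,\Omega^nY).
\]

Let $\cx_n$ be the set of isomorphism classes of non-projective indecomposable summands of $n$th syzygies. These sets decrease with $n$. The algebra is \emph{syzygy-finite} if one of them is finite, and in that case they stabilize at a set $\cx$. The \emph{syzygy matrix} of $H$ is indexed by the members of $\cx$ of infinite projective dimension. Its $(X,Y)$ entry is the multiplicity of $Y$ in $\Omega X$.

\begin{theorem}\label{thm:sing}
If two syzygy-finite algebras of infinite global dimension have $k$-linearly triangle equivalent singularity categories, then their syzygy matrices are strong shift equivalent.
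\end{theorem}

\proof
For an object $N$ of $\cs$, let $T(N)$ be the graded algebra with $T(N)_n=\cs(\Omega^{-n}N,N)$ and product $ab=a\circ\Omega^{-n}b$ for $a$ of degree $n$.

Let $M$ be the direct sum of the members of $\cx$. Since the $\cx_n$ stabilize at $\cx$, we have $\add\Omega M=\add M$ in the stable category, and $\Omega^nX\in\add M$ for every module $X$ and all large $n$. Hence every object of $\cs$ is a retract of a finite sum of copies of $M$.

Choose stable maps $y_i\colon\Omega M\to M$ and $z_i\colon M\to\Omega M$ with $\sum_iz_i\circ y_i=1$. Then $x_i=\Omega^{-1}z_i$ and $y_i$ form a frame for $T(M)$, with
\[
\psi(a)_{ij}=y_i\circ\Omega a\circ z_j .
\]
Thus the image $\Gamma$ of $\underline{\mathrm{End}}(M)$ in $T(M)_0$ is Markov. If $\Omega^na$ comes from the stable category then $a\in\theta^n\Gamma$, so this is a presentation.

As $\Gamma$ is a quotient of the finite-dimensional algebra $\underline{\mathrm{End}}(M)$, its indecomposable projectives correspond to those $X\in\cx$ which are non-zero in $\cs$. These are the ones of infinite projective dimension. Moreover $\psi$ sends the projection onto $X$ to an idempotent with image $\Omega X$. So $A_\Gamma$ is the syzygy matrix.

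Let $M'$ be the corresponding object for the second algebra, transported to $\cs$ along the equivalence. This does not change $T(M')$ up to graded isomorphism. Each of $M$ and $M'$ is a retract of a finite sum of copies of the other, so Corollary~\ref{cor:linking} applies to the two projections in $T(M\oplus M')$.
\endproof

For algebras with radical square zero, the link between singularity categories and Leavitt path algebras is due to Chen and Yang \cite{CY}, and Theorem~\ref{thm:sing} is then essentially Theorem~\ref{thm:leavitt}.

\section{Duplicial structure on pregroups}\label{sect:pregroups}

We turn to the second goal, where the duplicial operator appears as a duality on a monoidal category.

\subsection{Rotation}

A \emph{pregroup} is a partially ordered monoid in which each $x$ has adjoints $x^\ell$ and $x^r$, satisfying
\[
x^\ell x\le1\le xx^\ell,\qquad xx^r\le1\le x^rx .
\]
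It is \emph{lattice-ordered} if the order is a lattice. Multiplication by an element, on either side, has both adjoints, and so preserves joins and meets. The maps $x\mapsto x^\ell$ and $x\mapsto x^r$ are mutually inverse, reverse the order, and fix $1$. Furthermore,
\begin{equation}\label{eq:rot}
y\le x^r\iff xy\le1\iff x\le y^\ell .
\end{equation}

By \cite[Section~5.3]{GLS}, a duplicial structure on the nerve of a monoidal category amounts to an object $d$ and internal homs $[x,d]$, with $[1,d]=d$ and $[d,d]=1$. For a pregroup, \eqref{eq:rot} provides one with $d=1$. The operator $t$ sends an edge $x$ to $x^r$, and \eqref{eq:rot} rotates a triangle with one trivial edge. The structure is cyclic only when $x^\ell=x^r$ for all $x$, that is, for a group. We shall get round the failure of cyclicity by finding a function which is constant on the orbits of $t$.

Fix a lattice-ordered pregroup, and write $x^+=x\vee1$ and $x^-=x\wedge1$. Then $(x^\pm)^r=(x^r)^\mp$, and similarly for $\ell$. Reversing the multiplication and exchanging $\ell$ with $r$ gives another lattice-ordered pregroup, so every result has a \emph{mirror image}.

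\begin{lemma}\label{lem:pm}
For every $x$ we have $x^+x^-=x=x^-x^+$ and $x\wedge(x^r)^+\le1$.
\end{lemma}

\proof
Expanding the join gives $x^+x^-=xx^-\vee x^-\le x$, while expanding the meet gives $x^+x^-=x^+x\wedge x^+\ge x$. The second equation is the mirror image of the first.

Now put $u=x\wedge(x^r)^+$. Then $u^-u\le x^-(x^-)^r\le1$, and so $u=u^-u^+=u^-u\vee u^-\le1$.
\endproof

\begin{proposition}\label{prop:partition}
For every $x$ we have $x^-\vee(x^r)^-=1$.
\end{proposition}

\proof
Put $\kappa(x)=x^+\wedge(x^r)^+$. The product $\kappa(x)x^-$ is at most $x^+x^-=x$, and also at most $\kappa(x)\le(x^r)^+$. By Lemma~\ref{lem:pm} it is therefore at most $1$, and so
\begin{equation}\label{eq:fix}
\kappa(x)\,x^-\le x^-\le1 .
\end{equation}
Rotating by \eqref{eq:rot} gives $\kappa(x)\le(x^-)^\ell=(x^\ell)^+$, whence
\[
x^+\wedge(x^r)^+\le x^+\wedge(x^\ell)^+ .
\]
The mirror image of this inequality is its converse. Thus $\kappa(x)=\kappa(x^\ell)$: the function $\kappa$ is invariant under the duplicial operator.

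Write $\kappa$ for this common value, and observe that $\kappa^\ell=(x^\ell)^-\vee x^-$. Applying \eqref{eq:fix} to both $x$ and $x^\ell$, we find
\[
1\le\kappa\kappa^\ell=\kappa\,(x^\ell)^-\vee\kappa\,x^-\le(x^\ell)^-\vee x^-\le1 .
\]
So $(x^\ell)^-\vee x^-=1$ for all $x$. Replacing $x$ by $x^r$ gives the result.
\endproof

\subsection{Distributivity}

We first extend Proposition~\ref{prop:partition} to arbitrary pairs whose join is at least $1$.

\begin{lemma}\label{lem:cover}
If $1\le u\vee v$, then $u^-\vee v^-=1$.
\end{lemma}

\proof
Put $a=u^r$ and $b=v^r$, so that $a\wedge b\le1$, and let $c=a^+\wedge b^+$. Since $c^\ell=u^-\vee v^-$ and $c\ge1$, it suffices to show that $c\le1$.

We have $c\,(a^r)^-\le a^+(a^+)^r\le1$, and similarly $c\,(b^r)^-\le1$. Also, by Lemma~\ref{lem:pm},
\[
c\,a^-b^-\le ca^-\wedge cb^-\le a^+a^-\wedge b^+b^-=a\wedge b\le1 .
\]
On the other hand, Proposition~\ref{prop:partition} gives
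\[
1=\bigl(a^-\vee(a^r)^-\bigr)\bigl(b^-\vee(b^r)^-\bigr)\le a^-b^-\vee(a^r)^-\vee(b^r)^- .
\]
Multiplying this on the left by $c$ yields $c\le1$.
\endproof

What remains is the usual passage from prelinearity to distributivity, familiar from lattice-ordered groups and residuated lattices.

\begin{theorem}\label{thm:dist}
Every lattice-ordered pregroup is distributive.
\end{theorem}

\proof
Given $x,y,z$, put $u=yz^\ell$ and $v=zy^\ell$. Then
\[
1\le(y\vee z)(y\vee z)^\ell=y(y^\ell\wedge z^\ell)\vee z(y^\ell\wedge z^\ell)\le u\vee v ,
\]
so $u^-\vee v^-=1$ by Lemma~\ref{lem:cover}.

Let $w=x\wedge(y\vee z)$. We have $u^-w\le w\le x$, and
\[
u^-w\le u^-y\vee u^-z\le y\vee yz^\ell z=y .
\]
Thus $u^-w\le x\wedge y$, and symmetrically $v^-w\le x\wedge z$. Therefore
\[
w=u^-w\vee v^-w\le(x\wedge y)\vee(x\wedge z).
\]
The opposite inequality holds in every lattice.
\endproof

Let $F(\bbz)$ be the lattice-ordered pregroup of finite-to-one order-preserving maps $\bbz\to\bbz$. Galatos and Gallardo \cite{GG} proved that it generates the variety of distributive lattice-ordered pregroups, and that this variety has a decidable equational theory. The hypothesis of distributivity may now be dropped.

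\begin{corollary}
The variety of all lattice-ordered pregroups is generated by $F(\bbz)$, and its equational theory is decidable.
\end{corollary}

\begin{remark}
Suppose that a 2-category has lattices as its hom-categories, and that every morphism has both adjoints. For parallel morphisms $x,y,z$, the elements $u$ and $v$ in the proof of Theorem~\ref{thm:dist} lie in the lattice-ordered pregroup of endomorphisms of a single object. The same proof therefore shows that every hom-lattice is distributive.
\end{remark}

\end{document}
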